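\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thm}{Theorem}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\mcE{\mathcal{E}}
\def\mcF{\mathcal{F}}
\def\mcN{\mathcal{N}}
\def\mcR{\mathcal{R}}
\def\Lip{\operatorname{Lip}}
\numberwithin{equation}{section}

\begin{document}
\title{Elastic energies on Sierpinski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a class of planar Sierpinski carpets, we prove that the three effective elastic moduli decay with a common exponent, and that their ratios converge to limits independent of the material. The rescaled energies of linear elasticity converge to a self-similar form on the carpet. The class contains the carpets obtained by removing a central square of a given relative side less than $1/2$ from a sufficiently fine grid.
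\end{abstract}

\section{Introduction}\label{sec1}
This paper is about linear elasticity on Sierpinski carpets. Divide the unit square $\square$ into $k^2$ equal squares, remove some of them, and repeat the operation in each square that is left. After $n$ steps we have a perforated plate $F_n$, and the carpet is $K=\bigcap_nF_n$. The problem is to determine how the stiffness of $F_n$ decays.

The strain of a displacement field $u$ is $e(u)=\frac12(\nabla u+\nabla u^T)$. A \emph{material} is a quadratic form
\begin{equation}\label{material}
a(e)=\alpha(e_{11}+e_{22})^2+\beta(e_{11}-e_{22})^2+4\gamma e_{12}^2,\qquad \alpha,\beta,\gamma>0.
\end{equation}
These are the positive definite forms with the symmetries of the square, and $\beta=\gamma$ is the isotropic case. We put $|a|=\alpha+\beta+\gamma$. The \emph{effective tensor} of $F_n$ is
\[
a_n(A)=\inf\Big\{\int_{F_n}a(e(u)):\ u-Ax\text{ agrees on opposite sides of }\square\Big\},
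\]
where $u$ runs over continuous $H^1$ fields. For a symmetric carpet, $a_n$ is again of the form \eqref{material}, with moduli $\alpha_n,\beta_n,\gamma_n$.\vspace{0.2cm}

The scalar version of this problem is well understood. Barlow and Bass constructed Brownian motion on the carpet \cite{BB1} and proved that the resistance of $F_n$ is comparable to a geometric sequence \cite{BB2}. Kusuoka and Zhou \cite{KZ} constructed a self-similar Dirichlet form, and uniqueness was proved in \cite{BBKT}. Anisotropic conductors become isotropic at large scales \cite{BHHW,CCQ}. There is also a theory of scalar $p$-energies, see \cite{Ki,Y}.

For elasticity, the expected answer comes from physics. Bergman and Kantor \cite{BK} found a universal ratio of moduli on the Sierpinski gasket, where the renormalization is finite dimensional. Sheng and Tao \cite{ST} studied the carpet numerically. The computations of Oshmyan, Patlazhan and Timan \cite{OPT}, on a family of carpets, predict that all moduli obey a power law with one exponent, and that neither this exponent nor the limiting Poisson ratio depends on the material. We know of no proof of these predictions for any infinitely ramified fractal. Iterated homogenization \cite{Av} does not give one, because it lets the ratio of successive scales tend to infinity.

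The scalar proofs do not carry over. Elasticity has no maximum principle and no Markov process, so there are no Knight moves. A field cannot be truncated. Nor can it be continued by reflection, since its normal component changes sign.

We prove the predictions for the following carpets. Fix a symmetric \emph{pattern} $\Omega\subsetneq\square$, made of squares of side $1/k_0$ (Definition \ref{def21}). Let $t_0$ and $t_1$ be the proportions of horizontal and of diagonal lines on the torus that meet the holes of $\Omega$. For an integer $\ell$, subdivide $\Omega$ into squares of side $1/k$, where $k=\ell k_0$, and use these squares to generate $F_n$ and $K$.

\begin{thm}\label{thm1}
Suppose that $t_0<1/2$ and $t_0<t_1$. For every sufficiently large $\ell$ there are a number $r$ with $1-t_0\leq r\leq|\Omega|<1$, a material $a_\infty$, and a quadratic form $(\mcE,\mcF)$ on $C(K;\R^2)$, such that the following hold for every material $a$.

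(a). $\alpha_n\asymp\beta_n\asymp\gamma_n\asymp r^n$.

(b). $a_n/|a_n|\to a_\infty$ and $|a_{n+1}|/|a_n|\to r$. In particular, the Poisson ratio $(\alpha_n-\beta_n)/(\alpha_n+\beta_n)$ has a limit independent of $a$.

(c). The energies $|a_n|^{-1}\int_{F_n}a(e(u))$ $\Gamma$-converge to $\mcE$. This form is closed, densely defined and self-similar, and it vanishes exactly on rigid motions.
\end{thm}

Theorem \ref{thm54} gives the precise form of (c). If the hole is a central square of side $t<1/2$, then $t_0=t$ and $t_1=2t$. So the theorem applies, for example, when the central $\ell\times\ell$ block is removed from a $3\ell\times3\ell$ grid and $\ell$ is large. The integer $\ell$ stays fixed as $n\to\infty$. Our threshold for $\ell$ is not explicit, and we do not settle the case $\ell=1$ of the standard carpet.\vspace{0.2cm}

The method comes from the work of Cao and Qiu \cite{CQ} on unconstrained carpets, which replaced Knight moves by two analytic ideas. The first is the use of \emph{building bricks}: functions on cells are interpolated by a cutoff until their boundary values are linear, after which they can be glued freely. The second is strong recurrence, which turns an energy bound into a modulus of continuity. In \cite{CQ} the interpolation is paid for by the product inequality for Dirichlet forms, and that inequality is not available here. We multiply by the cutoff only on the boundaries of the cells, and then fill the cells again. The cost of this operation is a constant attached to the energy, and it enters the cost at the next level with the small factor $k^{-2}$. This allows us to homogenize one level at a time, with errors that do not accumulate. Explicit displacement and stress fields then show that the three moduli cannot drift apart. Strong recurrence provides the compactness needed for the limit.

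Several other ideas are borrowed. Homogenization scale by scale, and the comparison of coarse-grained Dirichlet and Neumann quantities, are used in \cite{AV,AK}. The comparison of decay rates for degenerate media is in the spirit of \cite{Sa,BHHW}. Our uniqueness proof subtracts two forms, as in \cite{BBKT}, and the estimate near the boundary has a scalar predecessor in \cite{HK}.\vspace{0.2cm}

Section \ref{sec2} describes the carpets. Section \ref{sec3} introduces three constants and constructs limit forms under a condition \textbf{(B)} on them. Section \ref{sec4}, the main part, proves \textbf{(B)}. In Section \ref{sec5} we show that the limit is unique and self-similar, using an estimate proved in Appendix \ref{AppA}.

The letter $c$ denotes positive constants that depend only on $\Omega$, and never on $\ell$. In Section \ref{sec4}, constants $C$ are also independent of $\ell$. Elsewhere, $C$ and the constants in $\asymp$ may depend on $\ell$ and on the material.

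\section{Geometry of the carpets}\label{sec2}
Let $\square=[0,1]^2$, and let $D_4$ be its group of isometries.

\begin{definition}[Patterns]\label{def21}
A \emph{pattern} is a union $\Omega\subsetneq\square$ of closed squares of the $1/k_0$ grid with the following properties.

\noindent\emph{(Symmetry).} $\Omega$ is invariant under $D_4$.

\noindent\emph{(Boundary included).} $\Omega$ contains every grid square that meets $\partial\square$.

\noindent\emph{(Connectivity).} $\Omega$ is connected.

\noindent\emph{(Non-diagonality).} If two squares of $\Omega$ meet only in a vertex, a third square of $\Omega$ contains that vertex.

For $j=0,1$, the \emph{shadow} $S_j\subset\R/\Z$ is the image of the open set $\square\setminus\Omega$ under $x\mapsto x_2-jx_1$. We write $t_j$ for its measure.
\end{definition}

From now on $\Omega$ is fixed, $t_0<1/2$, $t_0<t_1$, and $k=\ell k_0$ with $\ell\geq2$.\vspace{0.2cm}

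\textbf{Basic settings and notations.}

(1). Let $\Psi_w$, $w\in W_1$, be the homotheties from $\square$ onto the $|\Omega|k^2$ squares of the $1/k$ grid contained in $\Omega$. For $w\in W_m=W_1^m$ put $|w|=m$, $\Psi_w=\Psi_{w_1}\circ\cdots\circ\Psi_{w_m}$ and $x_w=\Psi_w(0)$. We identify $w$ with the \emph{$m$-cell} $\Psi_w\square$, and $F_m$ is the union of the $m$-cells. The \emph{$m$-skeleton} is the union of their boundaries. We write $\partial W_m$ for the set of $m$-cells meeting $\partial\square$, and $w\sim w'$ if two $m$-cells meet or coincide.

(2). A \emph{field} is an element of $X=C(\square;\R^2)$. A continuous map given on a closed subset is extended to $\square$ arbitrarily. We write $u_w=u\circ\Psi_w$, and $\|u\|$ is the norm in $L^2(\partial\square)$. For scalar or vector functions, $\|\varphi\|_{\Lip}=\sup|\varphi|+\Lip(\varphi)$.

(3). A \emph{rigid motion} is an affine field with zero strain. Let $\rho u$ be the orthogonal projection of $u$ onto the rigid motions in $L^2(\partial\square)$. Put
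\[
[u]=\|u-\rho u\|,\qquad D_m(u)=\sum_{w\in W_m}[u_w]^2.
\]

(4). A field $\chi$ is \emph{periodic} if it agrees on opposite sides of $\square$. Then $\int_{\partial\square}\chi\otimes\nu=0$, where $\nu$ is the outer normal, whereas $\int_{\partial\square}Ax\otimes\nu=A$. Hence, for periodic $\chi$ and symmetric $A$,
\begin{equation}\label{periodic}
|A|\leq c[Ax+\chi],\qquad\text{and}\qquad \|\chi\|\leq c[\chi]\ \text{ if }\int_{\partial\square}\chi=0.
\end{equation}

We will use the following properties.\vspace{0.2cm}

\textbf{(A1).} \emph{The $m$-cells containing a given point are connected through common sides. So are the cells of $W_1$, and the cells of $W_1\setminus\partial W_1$.}

\textbf{(A2).} \emph{The skeletons increase with $m$, and their union is dense in $K$.}

\textbf{(A3).} \emph{For $v\in H^1(\Omega;\R^2)$ we have $\|v\|_{H^1(\Omega)}\leq c(\|e(v)\|_{L^2(\Omega)}+\|\rho v\|)$. The trace map from $H^1(\Omega)$ to $L^2(\partial\square)$ is compact.}\vspace{0.2cm}

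The first claim in \textbf{(A1)} follows by induction on $m$. For the last one, note that $\ell\geq2$, so a chain of cells can be moved from the outer ring to the next ring. Property \textbf{(A2)} holds because the boundary is included. Property \textbf{(A3)} consists of Korn's inequality and the trace theorem on a connected Lipschitz domain, see \cite[Chapter I]{OSY}.

For a field $u$, attach to each $m$-cell $w$ the rigid motion $(\rho u_w)\circ\Psi_w^{-1}$. At each vertex, average the values of the motions attached to the $m$-cells containing it. Let $I_mu$ be the field on $F_m$ that has these vertex values and is bilinear on each $m$-cell. Then $I_0u=\rho u$, $I_m$ fixes rigid motions, and $\sup_{F_m}|I_mu-u|\to0$ as $m\to\infty$.

\begin{lemma}\label{lemma22}
For $w\in W_m$,
\begin{gather}
\|(I_mu)_w-\rho u_w\|_{\Lip}^2\leq c\sum_{w'\sim w}[u_{w'}]^2,\label{local}\\
\int_{F_m}|e(I_mu)|^2+\sum_{w\in W_m}\|(u-I_mu)_w\|^2+k^m\|u-I_mu\|^2\leq cD_m(u).\label{coarse}
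\end{gather}
If $\rho u=0$, then
\begin{equation}\label{korn}
\|I_1u\|_{H^1(\Omega)}^2+k^{-2}\sum_{w\in W_1}\|u_w\|^2\leq cD_1(u).
\end{equation}
\end{lemma}
\begin{proof}
A rigid motion is determined by its restriction to a segment. If $w,w'$ share a side, both attached motions are close to $u$ on that side, so they differ by at most $c([u_w]+[u_{w'}])$ on both cells. With \textbf{(A1)} this gives \eqref{local}. Summation gives \eqref{coarse}, since $\int|e(u)|^2$ is scale invariant in the plane and $\|v\|^2\leq k^{-m}\sum_{w\in\partial W_m}\|v_w\|^2$.

If $\rho u=0$, then $\|\rho I_1u\|\leq\|u-I_1u\|$, so \textbf{(A3)} and \eqref{coarse} bound the $H^1$ norm. The rest of \eqref{korn} follows from \eqref{coarse} and $k^{-2}\|(I_1u)_w\|^2\leq c\int_{\Psi_w\square}|I_1u|^2$.
\end{proof}

\section{Korn constants and limit forms}\label{sec3}
This section follows the scheme of \cite{KZ,CQ}. We work with general energies, because the estimates will later be applied to differences of limit forms.

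\begin{definition}\label{def31}
A \emph{cell energy} is a quadratic form $Q:X\to[0,\infty]$ that vanishes on rigid motions and is invariant under $u\mapsto (\nabla g)^{-1}u\circ g$ for $g\in D_4$. Put
\[
\mcR Q(u)=\sum_{w\in W_1}Q(u_w),\qquad Q^\flat(u)=\inf\{Q(v):v=u\text{ on }\partial\square\}.
\]
Let $\sigma(Q),\kappa(Q),\mu(Q)$ be the best constants in
\begin{align*}
[u]^2&\leq\sigma(Q)\,Q(u),\\
Q^\flat(p)&\leq\kappa(Q)\Lip(p)^2,\\
Q^\flat\big(\varphi\cdot(u-\rho u)\big)&\leq\mu(Q)\,\|\varphi\|_{\Lip}^2\,Q(u),
\end{align*}
where $u$ is a field, $p$ is a Lipschitz field and $\varphi$ is a Lipschitz scalar function. We call $Q$ \emph{regular} if all three are finite. Its \emph{effective tensor} is
\[
a_Q(A)=\inf\{Q(u):u-Ax\text{ is periodic}\}.
\]
\end{definition}

The value $a_Q(A)$ depends only on the symmetric part of $A$. By \eqref{periodic}, for regular $Q$ and symmetric $A$,
\begin{equation}\label{tensor}
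c^{-1}\sigma(Q)^{-1}|A|^2\leq a_Q(A)\leq\kappa(Q)|A|^2.
\end{equation}
By $D_4$-invariance, $a_Q$ is therefore a material.

Cells can be filled independently. Given $u$, we can find fields $v$ that equal $u$ on the $m$-skeleton and have $\mcR^mQ(v)$ arbitrarily close to $\sum_{w\in W_m}Q^\flat(u_w)$. We call this \emph{filling} $u$. In particular,
\begin{equation}\label{fill}
(\mcR^mQ)^\flat(u)\leq\sum_{w\in W_m}Q^\flat(u_w).
\end{equation}
The definitions and \eqref{local} also give
\begin{equation}\label{updown}
D_m(u)\leq\sigma(Q)\,\mcR^mQ(u),\qquad\sum_{w\in W_m}Q^\flat\big((I_mu)_w\big)\leq c\,\kappa(Q)D_m(u).
\end{equation}

For a material $a$, let $Q^a_0(u)=\int_\square a(e(u))$ if $u\in H^1$, and $Q_0^a(u)=\infty$ otherwise. Then $Q_n^a=\mcR^nQ^a_0$ is the elastic energy of $F_n$, and $a_{Q_n^a}=a_n$. We write $Q_n$ when $a(e)=|e|^2$. Clearly $Q_n^a\asymp Q_n$, uniformly in $n$. Korn's inequality on $\square$ shows that $Q_0$ is regular.\vspace{0.2cm}

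\textbf{(B).} \emph{The $Q_n$ are regular, and $\sup_n\big(\kappa(Q_n)\sigma(Q_n)+\mu(Q_n)\big)<\infty$.}

\begin{lemma}\label{lemma32}
Assume \textbf{(B)}. There is $r\in[1-t_0,|\Omega|]$ with $\kappa(Q_n)\asymp\sigma(Q_n)^{-1}\asymp r^n$.
\end{lemma}
\begin{proof}
Write $\kappa_n,\sigma_n$ for these constants. By \eqref{tensor} and \textbf{(B)}, $\kappa_n\sigma_n\asymp1$. By \eqref{fill}, $\kappa_n\leq|\Omega|^n\kappa_0$, so $\sigma_n\to\infty$. The horizontal segments of length one in $F_n$ have total height $(1-t_0)^n$, so testing with $p=(x_1,0)$ gives $\kappa_n\geq(1-t_0)^n$.

By \eqref{coarse} and \eqref{updown},
\[
[u]^2\leq2[I_mu]^2+2\|u-I_mu\|^2\leq C\sigma_mD_m(u)\leq C\sigma_m\sigma_nQ_{n+m}(u).
\]
Thus $\sigma_{n+m}\leq C\sigma_n\sigma_m$. Conversely, choose $u$ with $Q_m(u)=1$ and $[u]^2\geq\sigma_m/2$. Then $D_m(u)\leq\sigma_0$, so $[I_mu]^2\geq\sigma_m/4$ for large $m$, by \eqref{coarse}. Also $Q_{n+m}^\flat(I_mu)\leq C\kappa_n$, by \eqref{fill} and \eqref{updown}. Thus $\sigma_{n+m}\geq C^{-1}\sigma_n\sigma_m$ for large $m$. Fekete's lemma, applied in both directions, finishes the proof.
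\end{proof}

We give $X$ the \emph{skeleton topology}, defined by the seminorms $\|u_w\|$, $w\in\bigcup_mW_m$. It has a countable base. By \textbf{(A2)}, it identifies two fields exactly when they agree on $K$. Recall that $G_i$ \emph{$\Gamma$-converges} to $G$ if $G(u)\leq\liminf G_i(u_i)$ whenever $u_i\to u$, and each $u$ has a \emph{recovery sequence} $u_i\to u$ with $G_i(u_i)\to G(u)$. In a topological vector space with a countable base, every sequence of non-negative quadratic forms has a subsequence that $\Gamma$-converges to a non-negative quadratic form \cite[Theorems 8.5 and 11.10]{D}.

Assuming \textbf{(B)}, put
\[
\mcN(u)=\sup_{m\geq0}r^{-m}D_m(u),\qquad\mcF=\{u|_K:\mcN(u)<\infty\}.
\]

\begin{theorem}\label{thm33}
Assume \textbf{(B)}, and let $a$ be a material.

(a). For every field $u$, $\mcN(u)\leq C\liminf_nr^{-n}D_n(u)$. Moreover $v=u-\rho u$ satisfies
\[
\sup_K|v|^2\leq C\mcN(u),\qquad|v(x)-v(y)|^2\leq C\mcN(u)\,|x-y|^{-\log r/\log k}\quad(x,y\in K).
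\]

(b). If $n_i\to\infty$ and $r^{-n_i}Q^a_{n_i}(u_i)+\|u_i\|$ is bounded, then a subsequence of $(u_i)$ converges.

(c). Every sequence of integers tending to $\infty$ has a subsequence $(n_i)$ such that, for each $j\in\Z$, the forms $r^{-n_i-j}Q^a_{n_i+j}$ $\Gamma$-converge to a cell energy $E_j$. We have $E_j\asymp\mcN$ uniformly in $j$. Each of $\sigma(E_j),\kappa(E_j),\mu(E_j)$ is at most the lower limit of the corresponding constants of the approximating forms.
\end{theorem}
\begin{proof}
We begin with the strong recurrence estimate. Suppose that $D_m(u)\leq r^m$ for $m\leq n$, and let $w\in W_m$ with $m<n$. By \textbf{(A1)} and the proof of Lemma \ref{lemma22}, the motions attached to the $(m+1)$-cells in $w$ are within $Cr^{m/2}$ of each other. The boundaries of these cells cover the boundary of $w$, so the motions are also within $Cr^{m/2}$ of the one attached to $w$. By \eqref{local},
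\begin{equation}\label{telescope}
\sup_{F_{m+1}}|I_{m+1}u-I_mu|\leq Cr^{m/2}\qquad(m<n).
\end{equation}

(a). By \eqref{updown} and \eqref{coarse}, $D_m(I_nu)\leq\sigma(Q_{n-m})Q_n(I_nu)\leq Cr^{m-n}D_n(u)$. Letting $n\to\infty$ gives the first claim. Now let $\mcN(u)\leq1$ and $\rho u=0$. Summing \eqref{telescope} gives $\sup_K|u-I_mu|\leq Cr^{m/2}$, and $m=0$ is the uniform bound. The differences in \eqref{telescope} are piecewise bilinear and $k^2r>1$, so $|\nabla I_mu|\leq Ck^mr^{m/2}$. Two points of $K$ at distance less than $k^{-m}$ lie in $m$-cells that meet. Hence the values of $u$ at these points differ by at most $Cr^{m/2}$.

(b). By \eqref{updown}, $D_m(u_i)\leq Cr^m$ for $m\leq n_i$. By \eqref{telescope}, the fields $I_mu_i$ are bounded, and they lie in a finite dimensional space. Along a subsequence, $I_mu_i\to g_m$ for every $m$. By \eqref{telescope} again, $g_m$ converges uniformly on $K$ to a continuous $g$. For $m\geq|w|$, \eqref{coarse} gives $\|(u_i-I_mu_i)_w\|^2\leq Cr^m$. Hence $u_i\to g$.

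(c). The subsequence exists by a diagonal argument. Since $D_m$ is continuous, \eqref{updown} gives $\mcN\leq CE_j$. Testing with $I_{n_i+j}u$ gives $E_j\leq C\mcN$. The bound for $\sigma$ follows from the continuity of $[\,\cdot\,]$. For $\kappa$, take almost optimal fields with boundary values $p$ and apply (b). For $\mu$, take a recovery sequence $u_i\to u$, and do the same with the boundary values $\varphi\cdot(u_i-\rho u_i)$.
\end{proof}

\noindent\textbf{Remark.} If $H$ is a family of cells with disjoint interiors, of possibly different levels, then (a) applied to each $u_w$ gives
\begin{equation}\label{superadd}
\sum_{w\in H}r^{-|w|}\mcN(u_w)\leq C\mcN(u).
\end{equation}

\section{Building bricks and their application to \textbf{(B)}}\label{sec4}
We compare the constants of $Q'=\mcR Q$ with those of a regular cell energy $Q$. First we control $\mu(Q')$. Then we show that, for large $\ell$, $Q'$ behaves like the domain $\Omega$ made of the homogeneous material $a_Q$. Finally we test this description on explicit fields.

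In this section $\sigma,\kappa,\mu$ and $a=a_Q$, with moduli $\alpha,\beta,\gamma$, refer to $Q$. Primed symbols refer to $Q'$. We write $I=I_1$, and sums run over $w\in W_1$.

\subsection{Building bricks}
The following inequality is our substitute for the product rule.

\begin{lemma}\label{lemma41}
If the scalar function $\varphi$ vanishes at some point of $\square$, then
\[
Q^\flat(\varphi u)\leq c\Lip(\varphi)^2\big(\mu\,Q^\flat(u)+\kappa\|u\|^2\big).
\]
\end{lemma}
\begin{proof}
Write $\varphi u=\varphi\cdot(u-\rho u)+\varphi\,\rho u$. We have $\|\varphi\|_{\Lip}\leq c\Lip(\varphi)$ and $\Lip(\varphi\,\rho u)\leq c\Lip(\varphi)\|u\|$. This proves the bound with $Q(u)$ in place of $Q^\flat(u)$. Now minimize over fields with the boundary values of $u$.
\end{proof}

\begin{lemma}\label{lemma42}
$\mu'\leq2+c\,\kappa\sigma+c\,k^{-2}\mu$.
\end{lemma}
\begin{proof}
Let $\rho u=0$ and $\|\varphi\|_{\Lip}\leq1$. On a cell,
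\[
(\varphi u)_w=\varphi(x_w)u_w+(\varphi_w-\varphi(x_w))u_w,\qquad\Lip(\varphi_w)\leq k^{-1}.
\]
By \eqref{fill} and Lemma \ref{lemma41},
\[
(Q')^\flat(\varphi u)\leq(2+ck^{-2}\mu)Q'(u)+c\kappa k^{-2}\sum_w\|u_w\|^2.
\]
The last term is at most $c\kappa\sigma Q'(u)$, by \eqref{korn} and \eqref{updown}.
\end{proof}

\subsection{Fields with prescribed boundary values}
In this subsection we assume that $\kappa=1$ and $\sigma,\mu\leq M$. Constants $C$ may depend on $M$ and on the test functions involved. By \eqref{tensor}, $C^{-1}|A|^2\leq a(A)\leq|A|^2$ for symmetric $A$. The dual form of $a$ is
\[
a^*(\tau)=\sup_A\frac{(\tau:A)^2}{a(A)}=\frac{(\tau_{11}+\tau_{22})^2}{4\alpha}+\frac{(\tau_{11}-\tau_{22})^2}{4\beta}+\frac{\tau_{12}^2}{\gamma}.
\]

Let $\mathcal H$ be the Hilbert space obtained by completing the domain of $Q$ modulo its kernel. Given a matrix $A$, take a field of finite energy with boundary values $Ax$. Let $h_A\in\mathcal H$ be its component orthogonal to the periodic fields. Then $h_A$ is linear in $A$, and $Q(h_A)=a(A)$.

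\begin{lemma}\label{lemma43}
If $p:\R^2\to\R^2$ and $\Lip(p)\leq1$, then
\[
(Q')^\flat(p)\leq\int_\Omega a(e(p))+Ck^{-1/2}.
\]
\end{lemma}
\begin{proof}
Approximating $h_A$ for a basis of matrices, we find periodic fields $\chi_A$, linear in $A$, with $\int_{\partial\square}\chi_A=0$ and
\[
Q(Ax+\chi_A)\leq a(A)+k^{-1}|A|^2.
\]
Then $Q^\flat(\chi_A)\leq c|A|^2$, and $\|\chi_A\|\leq C|A|$ by \eqref{periodic}. Extend the boundary values of $\chi_A$ periodically to the grid lines of $\Z^2$.

Let $\delta=k^{-1/2}$, and let $q$ be a mollification of $p$ at scale $\delta$. Thus $|q-p|\leq\delta$, $|\nabla q|\leq c$ and $|\nabla^2q|\leq c/\delta$. Put $\varphi(x)=\min\{1,d(x,\partial\square)/\delta\}$, $g=p+\varphi\cdot(q-p)$ and $B=\varphi\nabla q$. Then $\Lip(g)\leq c$, $|B|\leq c$ and $\Lip(B)\leq c/\delta$. On the $1$-skeleton define
\[
u(x)=g(x)+k^{-1}\chi_{B(x)}(kx).
\]
This is continuous, and $u=p$ on $\partial\square$. On the boundary of a cell,
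\[
u_w=g_w+k^{-1}\chi_{B(x_w)}+k^{-1}\chi_{B_w-B(x_w)}.
\]
Lemma \ref{lemma41}, applied to each entry of $B$, shows that $Q^\flat$ of the last term is at most $Ck^{-2}(k\delta)^{-2}$. In particular $Q^\flat(u_w)\leq Ck^{-2}$ for every $w$. So the cells within distance $\delta$ of $\partial\square$ contribute at most $C\delta$ to \eqref{fill}.

On any other cell, $g_w$ differs from $k^{-1}\nabla q(x_w)x$ by a field with Lipschitz constant at most $c/(k^2\delta)$. Therefore
\[
Q^\flat(u_w)\leq k^{-2}\big(a(\nabla q(x_w))+C/(k\delta)\big).
\]
The sum of these terms is at most $\int_\Omega a(e(q))+C/(k\delta)$. By Jensen's inequality, $\int_\Omega a(e(q))\leq\int_\Omega a(e(p))+c\delta$.
\end{proof}

The lower bound is proved by duality. Below, a \emph{stress} is a function with values in the symmetric matrices.

\begin{lemma}\label{lemma44}
Let $\mathcal T$ be a compact set of stresses in $L^2(\Omega)$, and let $\eta>0$. If $\ell$ is large in terms of $M,\mathcal T,\eta$, then for every $\tau\in\mathcal T$ and every $u$ with $Q'(u)<\infty$,
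\[
\int_\Omega\tau:e(Iu)\leq\Big(\Big(\int_\Omega a^*(\tau)\Big)^{1/2}+\eta\Big)Q'(u)^{1/2}.
\]
\end{lemma}
\begin{proof}
We may assume $Q'(u)\leq1$ and $\rho u=0$. Then $D_1(u)\leq M$, so $\|Iu\|_{H^1(\Omega)}\leq C$ by \eqref{korn}. By approximation it suffices to treat a single smooth $\tau$ with compact support in the interior of $\Omega$.

For a constant stress $\tau_0$, let $A$ be the symmetric matrix with $a(A,B)=\tau_0:B$ for all $B$, and put $L_{\tau_0}(v)=Q(h_A,v)$. This functional vanishes on periodic fields. Hence it depends only on boundary values, and it is defined whenever $Q^\flat(v)<\infty$. It is linear in $\tau_0$, and
\begin{equation}\label{dual}
L_{\tau_0}(v)^2\leq a^*(\tau_0)Q^\flat(v),\qquad L_{\tau_0}(Bx)=\tau_0:B.
\end{equation}
We claim that
\begin{equation}\label{claim}
\Big|k^{-1}\sum_wL_{\tau(x_w)}(u_w)-\int_\Omega\tau:e(Iu)\Big|\leq C/k.
\end{equation}
The lemma follows from this, since by \eqref{dual} and the Cauchy--Schwarz inequality the first term is at most $(k^{-2}\sum_wa^*(\tau(x_w)))^{1/2}$.

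To prove \eqref{claim} we may take $\tau=\varphi\tau_0$, with $\varphi$ scalar. Write $L=L_{\tau_0}$ and $\tilde\varphi_w=\varphi_w-\varphi(x_w)$. Every side of a cell on which $\varphi$ does not vanish identically belongs to two cells. Hence $\sum_w(\varphi u)_w$ is periodic, and
\[
\sum_w\varphi(x_w)L(u_w)=-\sum_wL(\tilde\varphi_wu_w).
\]
Let $z_w=Iu(x_w)$. By \eqref{coarse} and \eqref{korn},
\[
\sum_w\|u_w-z_w\|^2\leq cD_1(u)+c\int_\Omega|\nabla Iu|^2\leq C.
\]
There are at most $k^2$ cells, so \eqref{dual} and Lemma \ref{lemma41} give
\[
\sum_w\big|L\big(\tilde\varphi_w\cdot(u_w-z_w)\big)\big|\leq\frac Ck\sum_w\big(Q(u_w)^{1/2}+\|u_w-z_w\|\big)\leq C.
\]
Next, $\tilde\varphi_w$ differs from $k^{-1}\nabla\varphi(x_w)\cdot x$ by a function with Lipschitz constant at most $Ck^{-2}$. By \eqref{dual},
\[
\big|L(\tilde\varphi_wz_w)-k^{-1}z_w\cdot\tau_0\nabla\varphi(x_w)\big|\leq Ck^{-2}|z_w|,
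\]
and these errors sum to at most $C$. Consequently, up to errors $C/k$,
\[
k^{-1}\sum_w\varphi(x_w)L(u_w)\approx-k^{-2}\sum_wz_w\cdot\tau_0\nabla\varphi(x_w)\approx-\int_\Omega Iu\cdot\tau_0\nabla\varphi.
\]
Integration by parts gives \eqref{claim}.
\end{proof}

\begin{corollary}\label{coro45}
Let $\varepsilon>0$. Let $p$ be a Lipschitz field on $\R^2$ such that $p-Ax$ is $\Z^2$-periodic, where $A\neq0$ is symmetric. Let $\tau$ be a smooth, $\Z^2$-periodic, divergence-free stress that vanishes on $\square\setminus\Omega$ and has mean $\bar\tau\neq0$. If $\ell$ is large in terms of $M,\varepsilon,p,\tau$, then
\begin{gather}
a'(A)\leq(1+\varepsilon)\int_\Omega a(e(p)),\qquad(a')^*(\bar\tau)\leq(1+\varepsilon)\int_\Omega a^*(\tau),\label{test}\\
\kappa'\leq c|a|,\qquad\sigma'\leq c(\alpha^{-1}+\beta^{-1}+\gamma^{-1}).\label{reset}
\end{gather}
\end{corollary}
\begin{proof}
The right sides of \eqref{test} and \eqref{reset} are at least $C^{-1}$, so small additive errors can be absorbed. The bounds for $a'(A)$ and $\kappa'$ now follow from Lemma \ref{lemma43}.

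By \eqref{coarse}, $\|u-Iu\|^2\leq Ck^{-1}Q'(u)$. If $u-Bx$ is periodic, then
\[
\tau:\text{-pairing gives}\quad\bar\tau:B=\int_{\partial\square}u\cdot\tau\nu=\int_\Omega\tau:e(Iu)+\int_{\partial\square}(u-Iu)\cdot\tau\nu.
\]
Apply Lemma \ref{lemma44} and minimize over $u$ to obtain the bound for $(a')^*(\bar\tau)$.

Finally, let $g\in L^2(\partial\square;\R^2)$ satisfy $\|g\|\leq1$ and $\rho g=0$. By \textbf{(A3)} and the Riesz theorem, there is a stress $\tau_g$ such that $\int_{\partial\square}g\cdot v=\int_\Omega\tau_g:e(v)$ for all $v\in H^1(\Omega)$. The map $g\mapsto\tau_g$ is the adjoint of a compact operator that depends only on $\Omega$. So the $\tau_g$ lie in a fixed compact subset of $L^2(\Omega)$. Applying Lemma \ref{lemma44} and taking the supremum over $g$, we get $[Iu]^2\leq c(\alpha^{-1}+\beta^{-1}+\gamma^{-1})Q'(u)$. Together with the bound for $\|u-Iu\|$, this proves the estimate for $\sigma'$.
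\end{proof}

The point of \eqref{reset} is that $c$ does not depend on $M$. It remains to keep the ratios of $\alpha,\beta,\gamma$ bounded.

\subsection{Verification of the estimates}
\begin{proposition}\label{prop46}
There are $\theta\in(0,1)$, $c_0>0$ and a function $V$ on regular cell energies, all depending only on $\Omega$, with the following properties. We have $\kappa\sigma+\mu\leq V(Q)\leq c(\kappa\sigma+\mu)$. For every $M$ there is $\ell(M)$ such that, if $\ell\geq\ell(M)$ and $V(Q)\leq M$, then $\mcR Q$ is regular and
\[
V(\mcR Q)\leq\theta V(Q)+c_0.
\]
\end{proposition}
\begin{proof}
The function $V$ will be invariant under multiplication of $Q$ by constants, so we may assume $\kappa=1$. Put
\[
s=1-t_0,\qquad g=1+t_0^2/s^2,\qquad Y=\alpha^{-1}+\beta^{-1}.
\]
The assumptions $t_0<t_1$ and $t_0<1/2$ say exactly that $(1-t_1)/s<1$ and $sg<1$. Fix $\varepsilon>0$ so small that
\[
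\theta_0:=\max\big\{(1-t_1+\varepsilon)(s^{-1}+\varepsilon),\ (s+\varepsilon)(g+\varepsilon),\ \tfrac12\big\}<1.
\]
We apply \eqref{test}, with a sufficiently small error, to finitely many fields that depend only on $\Omega$ and $\varepsilon$.\vspace{0.2cm}

\emph{Step 1. A conformal displacement.} Let $\zeta$ be the Weierstrass zeta function of $\Z+i\Z$. By Legendre's relation, $\zeta(z)-\pi\bar z$ is periodic. Take $p=\zeta(z-z_0)/\pi$ with $z_0$ in a hole, and modify it periodically inside the holes so that it is Lipschitz. Its mean gradient is $\operatorname{diag}(1,-1)$. On $\Omega$ it is holomorphic, so its strain is a multiple of the identity. Using this field, and also $p=(x_1,-x_2)$, we get
\begin{equation}\label{in1}
\beta'\leq c\min\{\alpha,\beta\}.
\end{equation}

\emph{Step 2. Sliding along the lines that meet a hole.} Let $j\in\{0,1\}$. Choose finitely many disjoint arcs $J_i\subset S_j$ that cover almost all of $S_j$, and intervals $U_i$, so that each parallelogram $\{x_1\in U_i,\ x_2-jx_1\in J_i\}$ lies in a hole modulo $\Z^2$. Let $h_i$ be a Lipschitz function with $h_i(y+1)=h_i(y)+1$ and $h_i'=0$ outside $U_i+\Z$. Let $\vartheta_i:\R/\Z\to[0,1]$ be Lipschitz, supported in $J_i$, and equal to $1$ on almost all of $J_i$. The function
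\[
f_j(x)=\sum_i\vartheta_i(x_2-jx_1)\big(h_i(x_1)-x_1\big)
\]
is $\Z^2$-periodic, and $1+(\partial_1+j\partial_2)f_j=1-\sum_i\vartheta_i(x_2-jx_1)$ on $\Omega$. We can thus arrange that
\[
\int_\Omega\big(1+(\partial_1+j\partial_2)f_j\big)^2\leq1-t_j+\varepsilon/2.
\]
For $p=(x_1+f_0,0)$ we have
\[
a(e(p))=(\alpha+\beta)(1+\partial_1f_0)^2+\gamma(\partial_2f_0)^2.
\]
For $p=(\frac{x_1+x_2}2+f_1)(1,1)$ we have
\[
a(e(p))=(\alpha+\gamma)(1+\partial_1f_1+\partial_2f_1)^2+\beta(\partial_1f_1-\partial_2f_1)^2.
\]
Hence
\begin{equation}\label{in2}
\alpha'+\beta'\leq(s+\varepsilon)(\alpha+\beta)+c\gamma,\qquad\alpha'+\gamma'\leq(1-t_1+\varepsilon)(\alpha+\gamma)+c\beta.
\end{equation}

\emph{Step 3. Tension and shear.} Choose a smooth function $\psi$ on $\R/\Z$ that vanishes on $S_0$, has mean $1$, and has $\int\psi^2$ close to $1/s$. The stress with $\tau_{11}=\psi(x_2)$ and all other entries zero gives
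\begin{equation}\label{in3}
Y'\leq(s^{-1}+\varepsilon)Y.
\end{equation}
Next let $\phi=1-\psi$, and let $\Phi$ be a primitive of $\phi$. It is periodic because $\phi$ has mean zero. Define
\[
\tau_{12}=1-\phi(x_1)\phi(x_2),\qquad\tau_{11}=\Phi(x_1)\phi'(x_2),\qquad\tau_{22}=\phi'(x_1)\Phi(x_2).
\]
This stress is divergence-free. It vanishes on $S_0\times S_0$, which contains the holes by symmetry. Its mean has entries $\bar\tau_{12}=1$ and $\bar\tau_{11}=\bar\tau_{22}=0$. Also $\int_\square\tau_{12}^2=1+(\int\psi^2-1)^2$, which is close to $g$. Hence
\begin{equation}\label{in4}
1/\gamma'\leq(g+\varepsilon)/\gamma+cY.
\end{equation}

\emph{Step 4. The function $V$.} Put
\[
y_1=\beta Y,\quad y_2=(\alpha+\gamma)Y,\quad y_3=(\alpha+\beta)/\gamma,\quad y_4=\kappa\sigma,\quad y_5=\mu.
\]
By \eqref{tensor}, $y_1,y_2,y_3\leq cy_4$. Multiplying the inequalities above in pairs gives
\begin{align*}
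y_1'&\leq c&&\text{by \eqref{in1} and \eqref{in3}},\\
y_2'&\leq\theta_0y_2+cy_1&&\text{by \eqref{in2} and \eqref{in3}},\\
y_3'&\leq\theta_0y_3+c(1+y_1+y_2)&&\text{by \eqref{in2} and \eqref{in4}},\\
y_4'&\leq c(1+y_1+y_2+y_3)&&\text{by \eqref{reset}},\\
y_5'&\leq\theta_0y_5+2+cy_4&&\text{by Lemma \ref{lemma42}, for large }\ell.
\end{align*}
This system is triangular. So $V=\sum_{i=1}^5\Lambda^{5-i}y_i$ has the required properties with $\theta=(1+\theta_0)/2$, provided $\Lambda$ is large in terms of $c$ and $\theta_0$.
\end{proof}

\begin{proof}[Proof of \textbf{(B)}]
Let $M_0=\max\{V(Q_0),c_0/(1-\theta)\}$, which does not depend on $\ell$. If $\ell\geq\ell(M_0)$, induction gives $V(Q_n)\leq M_0$ for all $n$.
\end{proof}

\section{Self-similar forms}\label{sec5}
From now on $\ell\geq\ell(M_0)$, and $\ell$ is large enough for Lemma \ref{lemmaA}. We first show that the limits in Theorem \ref{thm33} respect the renormalization. We then prove that there is only one such family of limits, up to a constant factor.

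\begin{definition}\label{def51}
An \emph{orbit} is a family $(E_j)_{j\in\Z}$ of cell energies such that $E_{j+1}=r^{-1}\mcR E_j$ for all $j$, and $E_j\asymp\mcN$ uniformly in $j$.
\end{definition}

\begin{lemma}\label{lemma52}
The limits $(E_j)$ in Theorem \ref{thm33}(c) form an orbit. Moreover, $r^{-n_i-j}a_{n_i+j}\to a_{E_j}$ for each $j$.
\end{lemma}
\begin{proof}
Let $J_nu$ be the piecewise bilinear interpolation of the values of $u$ at the vertices of the $n$-cells. Fix $j$, and write $n=n_i+j$ and $G_i=r^{-n}Q^a_n$. We claim that every $u$ with $\mcN(u)<\infty$ has a recovery sequence for $G_i$ that equals $v_i=J_nu$ on $\partial\square$.

We have $v_i\to u$. By Theorem \ref{thm33}(a), $Q^a_0((v_i)_w)\leq C\mcN(u_w)$ for $w\in W_n$. By \eqref{superadd}, $G_i(v_i)$ is therefore bounded, and the part of it that lies in the cells of $\partial W_m$ is at most
\[
C\varepsilon_m,\qquad\text{where}\quad\varepsilon_m=r^{-m}\sum_{w\in\partial W_m}\mcN(u_w).
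\]
By Lemma \ref{lemmaA}, $\varepsilon_m\to0$.

Let $u_i\to u$ be any recovery sequence. Fix $m<m'$, and put
\[
\varphi=\max\{0,1-k^md(\cdot,\partial\square)\},\qquad z_i=u_i+\varphi\cdot(v_i-u_i).
\]
We fill $z_i$ on the $m'$-skeleton, using the cell energy $\tilde Q=r^{-n}Q^a_{n-m'}$, for which $\mcR^{m'}\tilde Q=G_i$. For $w\in W_{m'}$, the field $(z_i)_w$ is the sum of
\[
(1-\varphi(x_w))(u_i)_w+\varphi(x_w)(v_i)_w\qquad\text{and}\qquad(\varphi_w-\varphi(x_w))(v_i-u_i)_w.
\]
By convexity, the first terms have total energy at most $G_i(u_i)+C\varepsilon_m$. By Lemma \ref{lemma41} and \textbf{(B)}, the second terms can be filled with total energy at most
\[
Ck^{2(m-m')}\Big(G_i(v_i-u_i)+r^{-m'}\sum_{w\in W_{m'}}\|(v_i-u_i)_w\|^2\Big).
\]
This tends to zero if we let $i\to\infty$ and then $m'\to\infty$. The filled fields equal $v_i$ on $\partial\square$ and converge to $u$ on the $m'$-skeleton. A diagonal argument with $m\to\infty$ proves the claim.

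The inequality $E_{j+1}\geq r^{-1}\mcR E_j$ follows by restricting a recovery sequence to the $1$-cells. Conversely, suppose $\mcR E_j(u)<\infty$. Take recovery sequences for the $u_w$, $w\in W_1$, as in the claim. They agree along common sides, where they equal $J_{n+1}u$. Gluing them gives the opposite inequality.

If $u-Ax$ is periodic, then so is $J_nu-Ax$. Hence the claim gives $\limsup r^{-n}a_n(A)\leq a_{E_j}(A)$. For the lower bound, normalize almost minimizing fields by \eqref{periodic} and apply Theorem \ref{thm33}(b).
\end{proof}

\begin{proposition}\label{prop53}
If $\ell$ is sufficiently large, any two orbits are proportional.
\end{proposition}
\begin{proof}
Fix an orbit $(E_j)$ obtained from the forms $Q_n$. By Theorem \ref{thm33}(c), $\kappa(E_j)\sigma(E_j)\leq M_0$ and $\mu(E_j)\leq M_0$. Every orbit is comparable to this one, so it consists of regular energies.\vspace{0.2cm}

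\emph{Step 1.} We show that every orbit $(E'_j)$ satisfies
\begin{equation}\label{sandwich}
\frac{r^{-m}D_m(u)}{\sigma(E'_{j-m})}\leq E'_j(u)\leq c\liminf_{m'\to\infty}\kappa(E'_{j-m'})\,r^{-m'}D_{m'}(u)
\end{equation}
for all $m$ and all $u$ with $\mcN(u)<\infty$. The left inequality is \eqref{updown}. For the right one, note that $\mcN$ is lower semicontinuous and, by Theorem \ref{thm33}(a), controls the uniform norm modulo rigid motions. So $\mcF$ is a Hilbert space for $E'_j+\|\cdot\|^2$. A bounded sequence in this space that converges in the skeleton topology also converges weakly. Hence $E'_j$ is lower semicontinuous. Now fill $I_{m'}u$ using $E'_{j-m'}$. The resulting fields converge to $u$, and \eqref{updown} bounds their energies as required.\vspace{0.2cm}

\emph{Step 2.} For an orbit $(E'_j)$, let $\lambda_-$ and $\lambda_+$ be the infimum and the supremum of $E'_j(u)/E_j(u)$, over all $j$ and all $u$ with $0<\mcN(u)<\infty$. We show that
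\begin{equation}\label{diam}
\sup_j\kappa(E_j')\sigma(E_j')\leq M_0\quad\Longrightarrow\quad\lambda_+/\lambda_-\leq\Delta,
\end{equation}
where $\Delta\geq1$ depends only on $\Omega$. Let $\lambda_i=\kappa(E'_i)/\kappa(E_i)$. Using \eqref{sandwich} for both orbits, in both orders, we obtain
\[
(cM_0)^{-1}\Big(\limsup_{i\to-\infty}\lambda_i\Big)E_j\leq E'_j\leq cM_0\Big(\liminf_{i\to-\infty}\lambda_i\Big)E_j
\]
for every $j$. This gives \eqref{diam} with $\Delta=(cM_0)^2$.\vspace{0.2cm}

\emph{Step 3.} Let $(E'_j)$ be any orbit, and suppose that $\lambda_-<\lambda_+$. Put $\delta=(\lambda_+-\lambda_-)/\Delta$, and define
\[
E''_j=E'_j-\lambda_-E_j+\delta E_j
\]
on the common domain, with the value $\infty$ elsewhere. This is an orbit. The infimum and the supremum of $E''_j/E_j$ are $\delta$ and $(\Delta+1)\delta$. Hence $V(E''_j)\leq M_1:=c(\Delta+1)M_0$ for all $j$, and $M_1$ depends only on $\Omega$.

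Assume that $\ell\geq\ell(M_1)$. Iterating Proposition \ref{prop46} from $j-m$ to $j$, and letting $m\to\infty$, gives $V(E''_j)\leq c_0/(1-\theta)\leq M_0$. Now \eqref{diam} for $(E_j'')$ says that $\Delta+1\leq\Delta$. This contradiction shows that $\lambda_-=\lambda_+$.
\end{proof}

\begin{theorem}\label{thm54}
Let $\ell$ be sufficiently large. There is a cell energy $\mcE\asymp\mcN$, depending only on the restriction of a field to $K$, such that
\[
\mcE(u)=r^{-1}\sum_{w\in W_1}\mcE(u\circ\Psi_w)\qquad\text{for every }u\in C(K;\R^2).
\]
Its domain $\mcF$ consists of H\"older continuous fields, is dense in $C(K;\R^2)$, and is complete for $\mcE+\|\cdot\|^2$. Its kernel consists of the rigid motions. For every material $a$, the forms $|a_n|^{-1}Q_n^a$ $\Gamma$-converge to $\mcE$ in the skeleton topology, and
\[
a_n/|a_n|\to a_\mcE,\qquad|a_{n+1}|/|a_n|\to r.
\]
\end{theorem}
\begin{proof}
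Let $(E_j)$ be the orbit fixed above. Its shift $(E_{j+1})$ is also an orbit, so $E_{j+1}=\lambda E_j$ for a constant $\lambda$. Since $E_j\asymp\mcN$ uniformly, $\lambda=1$. Let $\mcE$ be the multiple of $E_0$ with $|a_\mcE|=1$. Then $\mcE=r^{-1}\mcR\mcE$.

The H\"older continuity and the description of the kernel follow from Theorem \ref{thm33}(a). Completeness was shown in Step 1 above. For density, take a Lipschitz field $p$ and fill it on the $m$-skeleton. We get $u$ with $\mcE(u_w)\leq Ck^{-2m}$ for all $w\in W_m$, so $u\in\mcF$. Theorem \ref{thm33}(a), applied in each cell, gives $\sup_K|u-p|\leq Ck^{-m}$.

Let $a$ be a material. By Lemma \ref{lemma52} and Proposition \ref{prop53}, every sequence of integers tending to $\infty$ has a subsequence $(n_i)$ with the following property. For some $\lambda>0$ and all $j$, the forms $r^{-n_i-j}Q^a_{n_i+j}$ $\Gamma$-converge to $\lambda\mcE$, and $r^{-n_i-j}a_{n_i+j}\to\lambda a_\mcE$. In particular $r^{-n_i-j}|a_{n_i+j}|\to\lambda$. So the three asserted limits hold along $(n_i)$. They do not depend on the subsequence, and therefore they hold along the full sequence.
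\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Part (a) follows from \textbf{(B)}, Lemma \ref{lemma32} and \eqref{tensor}. Parts (b) and (c) follow from Theorem \ref{thm54}, with $a_\infty=a_\mcE$.
\end{proof}

\noindent\textbf{Remark.} Lemma \ref{lemma32} also covers other boundary conditions. The least energy of a field on $F_n$ with fixed non-rigid Lipschitz boundary values $p$ lies between $\sigma(Q^a_n)^{-1}[p]^2$ and $\kappa(Q^a_n)\Lip(p)^2$. It is therefore comparable to $r^n$.

\appendix
\section{Energy near the boundary}\label{AppA}
We prove the estimate that was used in Lemma \ref{lemma52}.

\begin{lemma}\label{lemmaA}
Assume \textbf{(B)}, and let $\ell$ be large in terms of $\Omega$. If $\mcN(u)<\infty$, then
\[
\varepsilon_m=r^{-m}\sum_{w\in\partial W_m}\mcN(u_w)\to0\qquad\text{as }m\to\infty.
\]
\end{lemma}
\begin{proof}
We first show that every field $v$ satisfies
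\begin{equation}\label{onestep}
[v]^2\leq\frac ck\sum_{w\in\partial W_1}[v_w]^2+C\sum_{w\in W_1\setminus\partial W_1}[v_w]^2.
\end{equation}
Denote the last sum by $T$. By \textbf{(A1)}, the motions attached to the cells of $W_1\setminus\partial W_1$ are all within $CT^{1/2}$ of one rigid motion $R$. Each cell $w\in\partial W_1$ meets one of these cells. As in Lemma \ref{lemma22}, it follows that
\[
\|(v-R)_w\|^2\leq c\sum_{w'\sim w}[v_{w'}]^2+CT.
\]
Since $[v]^2\leq k^{-1}\sum_{w\in\partial W_1}\|(v-R)_w\|^2$, we obtain \eqref{onestep}.

Let $H_n$ be the set of $(n+1)$-cells that lie in a cell of $\partial W_n$ but do not meet $\partial\square$. Put
\[
\omega_n=r^{-n-1}\sum_{w\in H_n}\mcN(u_w),\qquad b_n=r^{-n}\sum_{w\in\partial W_n}[u_w]^2.
\]
The cells of $\bigcup_nH_n$ have disjoint interiors, so $\sum_n\omega_n<\infty$ by \eqref{superadd}. Also $b_n\leq\mcN(u)$. Applying \eqref{onestep} to each $u_w$, $w\in\partial W_n$, gives
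\[
b_n\leq\frac ck\,b_{n+1}+C\omega_n.
\]
If $k\geq2c$, this forces $\limsup b_n=0$.

For $n>m$, an $n$-cell contained in a cell of $\partial W_m$ either belongs to $\partial W_n$ or lies in a cell of $H_i$ with $m\leq i<n$. By Theorem \ref{thm33}(a),
\[
\varepsilon_m\leq C\liminf_{n\to\infty}\Big(b_n+\sum_{i=m}^{n-1}\omega_i\Big)=C\sum_{i\geq m}\omega_i,
\]
which tends to zero.
\end{proof}

\end{document}
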